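\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\proofend}{\hspace*{\fill} $\Box$\\}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.} {\it #2}\par\smallskip\noindent{\it Proof. \;}}
\def\FF{\mathbb{F}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\cp{{\mathcal P}}
\def\ch{{\mathcal H}}
\def\gf{\varphi}
\def\eps{\varepsilon}
\def\ra{\rightarrow}
\def\Hom{\operatorname{Hom}}
\def\dist{\operatorname{dist}}
\def\Crit{\operatorname{Crit}}

\begin{document}

\title[Closed characteristics on reversible hypersurfaces]
{Infinitely many closed characteristics on reversible starshaped
hypersurfaces over spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A fibrewise starshaped hypersurface in $T^*S^n$ carries a closed
characteristic, but it may carry only finitely many.
We show that for $n \ge 3$ it carries infinitely many if it is invariant
under time reversal. No convexity, non-degeneracy or index assumption is needed.
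\end{abstract}

\maketitle

\noindent
Let $Q$ be a closed manifold. A hypersurface $S \subset T^*Q$ is
{\it starshaped}\, if $S = \{H=1\}$ for a smooth positive function $H$ on
$T^*Q \setminus Q$ which is positively homogeneous of degree one on the fibres.
It is {\it reversible}\, if $H(q,-p) = H(q,p)$.
The closed characteristics on $S$ are the circles traced by the periodic orbits
of the Hamiltonian flow $\gf^t$ of $H$. They form a set $\cp(S)$, and we write
$A(x)$ for the minimal period of $x \in \cp(S)$.
By a {\it period}\, we mean a positive integer multiple of some $A(x)$.

The almost existence theorem \cite{HZ,MS} finds one closed characteristic on almost
every hypersurface of a thickening of finite capacity, and for starshaped
hypersurfaces $\cp(S) \ne \emptyset$ by \cite{HV}.
One would like to know how many there are.
If the Betti numbers of the free loop space of $Q$ are unbounded, then
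$\cp(S)$ is infinite, see \cite{GM,HM,Mc}.
This criterion does not apply to spheres, and Katok's non-reversible
Finsler metrics \cite{Zi} show that $\cp(S)$ can then be finite.
The recent preprint \cite{O} shows that every Riemannian metric on $S^n$ has
infinitely many closed geodesics; see \cite{CDZ,W} for other manifolds.
Its proof rests on filling estimates for the length functional and on the
resonance theorem of \cite{HR}, and thus on the convexity of the fibres of $S$.
Without convexity there is no length functional, and Morse indices
can tend to $-\infty$. Our main result is that reversibility alone suffices.

\bigskip \noindent
{\bf Theorem~1.}
{\it Every reversible starshaped hypersurface in $T^*S^n$, $n \ge 3$,
carries infinitely many closed characteristics.}

\bigskip
The plan of Steps 6, 8 and 9 below is due to \cite{O}: one counts the reflection
equivariant classes of a sublevel which do not come from the loop space, compares
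this number for loops and for their doubles, and uses the evaluation class $e$
to exclude equality. The difficulty is to show that the number is bounded.
This is done in Steps 4 and 5, which are the new part of the argument: the sheaf
that quantizes $\gf^t$ stays at bounded distance from those of the round geodesic flow.
Related bounds are known for geodesic flows \cite{HR,O}, and for Reeb flows with
finitely many closed characteristics of non-zero mean index \cite{SZ}.
The alternative in Step~4 is modelled on the use of Poincar\'e duality in \cite{EP}.
We do not use any result of \cite{CDZ,O,SZ,W}.

\bigskip
\noindent {\it Proof. \;}
Let $Q \subset \RR^{n+1}$ be the unit sphere and set $d=n-1$.
We can assume that only finitely many $x \in \cp(S)$ have $A(x)$ below any given bound.
Coefficients are in $\FF = \ZZ/2$. Sheaves are objects of the bounded below derived
category, see \cite{KS}. The subscript of an equivariant cohomology group
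denotes the group or its generator. The superscript $\circ$ refers to the round
Hamiltonian $|p|$.

\step{1}{The periodic orbits are the critical points of functions $\theta_k$
in finitely many variables.}
We use homogeneous generating functions, as in \cite{Gi}.
For $q' \ne -q$ let $\bar q = (q+q')/|q+q'|$ and $v = q'-q \in T_{\bar q}Q$.
This identifies a neighbourhood of the diagonal $\Delta$ with an open subset of $TQ$.
Under the canonical identification $T^*(TQ) \cong T^*(T^*Q)$, the graph of $\gf^s$
becomes, for $|s| \le s_0$, a Lagrangian section close to the zero section.
It is the differential of a unique function $h_s(\bar q,\xi)$, $\xi \ne 0$,
homogeneous of degree one in $\xi \in T_{\bar q}Q$. This means that
$G_s = \langle \xi,v\rangle - h_s(\bar q,\xi)$ generates $\gf^s$:
the zeros of $\partial_\xi G_s$ parametrize the graph of $\gf^s$ through
$\gf^s(q,-\partial_qG_s) = (q',\partial_{q'}G_s)$.
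We have $h_0=0$, and $\partial_sh_s>0$ by the Hamilton--Jacobi equation.
Reversibility and uniqueness imply that $h_s$ is even in $\xi$.

Let $\chi$ be a cut-off function of $|v|$ which is $1$ exactly for $|v| \le \frac12$
and $0$ for $|v| \ge 1$. For $\xi \in \RR^{n+1}$ with projection $\bar\xi$ to $T_{\bar q}Q$ we set
\[
F_s(q,q',\xi) = \chi\, |\bar\xi|\, G_s(q,q',\bar\xi)
+ (1-\chi)\,|\xi| \bigl( \langle \xi,v\rangle - s|\xi| \bigr) + \langle \xi, q+q'\rangle^2 .
\]
This is a $C^1$-function on $Q \times Q \times \RR^{n+1}$, homogeneous of degree two
in $\xi$, and $F_s(q',q,-\xi) = F_s(q,q',\xi)$. Since $v \perp q+q'$,
the following holds for $s_0$ small.
\begin{itemize}
\item[$\bullet$] $\partial_sF_s \le 0$, with strict inequality where $F_s \le 0$ and $\xi \neq 0$.
\item[$\bullet$] Where $\chi<1$ and $\xi \ne 0$, the $\xi$-derivative of $F_s$ in direction $v$
is positive, and $F_s$ runs from $-\infty$ to $\infty$ on the lines in this direction.
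\item[$\bullet$] For $\xi \neq 0$, the equation $\partial_\xi F_s=0$ means that $|v|<\frac12$,
$\xi=\bar\xi$ and $\partial_\xi G_s=0$. Near such points $F$ is smooth, and at them $F=0$ and
$dF = |\xi|\,dG$. Thus $F_s$ also generates $\gf^s$.
\end{itemize}
For $0 \le t < ks_0$ consider the increasing family of closed cones
\[
X_t = X_t^k = \Bigl\{ (q_j,\xi_j)_{j \in \ZZ/k} \;\Big|\;
\sum\nolimits_j F_{t/k}(q_j,q_{j+1},\xi_j) \le 0 \Bigr\} ,
\]
and let $\Sigma_t$ be the intersection of $X_t$ with the closed manifold $\{\sum |\xi_j|^2=1\}$.
By the first property, $\theta_k(z) = \min \{t \mid z \in \Sigma_t\}$ is a proper
$C^1$-function from an open subset of this manifold to $]0,ks_0[$.
Its critical points at level $t$ are the critical points of the above sum.
At such a point the two covectors at each vertex $q_j$ agree. The covectors of the
$j$th edge vanish exactly if $\xi_j=0$, and so no $\xi_j$ vanishes.
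Hence the critical set $\Crit_t$ at level $t$ is the fixed point set of $\gf^t$ on $S$.
As for any generating family, the kernel of the Hessian of the sum is
$\ker (d\gf^t-1)$. The nullity of $\theta_k$ is its dimension minus one.

If $k$ is even, $\theta_k$ and $X_t$ are invariant under the commuting involutions
\[
\sigma (q_j,\xi_j) = (q_{-j},-\xi_{-j-1}), \qquad
\rho (q_j,\xi_j) = (q_{j+k/2},\xi_{j+k/2}) .
\]
Let $V$ be the group they generate. The fixed set of $\rho$ in $X^{2k}_{2t}$ is $X^k_t$.
The involutions $\sigma$ and $\sigma\rho$ map no critical circle to itself.
Otherwise $(q,p) \mapsto (q,-p)$ would reverse the orientation of a closed
characteristic and hence fix a point of $S$, which it does not.

\step{2}{The cohomology of $X_t$ is computed by a one-parameter group of sheaves.}
Write $\circ$ for the composition of kernels, $\delta_y$ for the skyscraper at $y$,
and $K^y = K \circ \delta_y$ for the restriction of a kernel $K$ to $Q \times \{y\}$.
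By \cite[Sections 3 and 4]{GKS} there is a unique sheaf on $Q \times Q \times \RR$
which restricts to $\FF_\Delta$ at $t=0$ and whose microsupport, off the zero section,
lies in the Lagrangian movie of the flow. Its slices $K_t$ are bounded complexes with the
following properties.
\begin{itemize}
\item[(K1)] $K_s \circ K_t \cong K_{s+t}$. In particular $K_t \circ$ is an equivalence.
These isomorphisms are unique, since $\Hom(K_t,K_t)=\FF$.
\item[(K2)] There are continuation morphisms $K_t \ra K_s$ for $t \ge s$, compatible
with each other and with (K1).
\item[(K3)] If $L$ has locally constant cohomology, then $K_t \circ L \ra K_s \circ L$ is an isomorphism.
\end{itemize}
It follows that for such $L$ and any $F$, continuation induces isomorphisms
\begin{equation} \label{e:hom}
\Hom (L, K_t \circ F) \cong \Hom (L,F) .
\end{equation}

If $f$ and $g$ are continuous and homogeneous of degree two on two vector spaces,
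restriction from $\{f+g \le 0\}$ to $\{f \le 0\} \times \{g \le 0\}$ is an isomorphism in
compactly supported cohomology $H_c^*$. Indeed, the complement has two open parts,
each of which is a product with a closed half-line. We refer to this as the {\it join property}.

We have $h_s^\circ = 2 \sin (s/2) |\xi|$. Let $s \ge 0$. If $\dist(q,q') \le s$,
the join property shows that restriction from $\{\xi \mid F_s^\circ \le 0\}$
to $T_{\bar q}Q$ is an isomorphism in $H_c^*$.
If $\dist(q,q')>s$, then $H_c^*$ of this set vanishes. For $\chi=1$ it reduces to the complement of
an open convex cone in $T_{\bar q}Q$, and for $\chi<1$ it is a bundle of closed half-lines.

Now push the constant sheaf on $\{F \le 0\}$ to $Q \times Q \times\, ]{-s_0},s_0[$ with proper supports.
As $F_0=F_0^\circ$, we get $\FF_\Delta[-n]$ at $s=0$.
The microsupport estimates \cite[5.3.3 and 5.4.4]{KS}, applied on $\{|\xi|=1\}$,
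and the third property of $F$ show that the microsupport is the required one.
The slices are therefore $K_s[-n]$, and continuation is restriction to a closed subset.
Choose $c \ge 1$ such that $F_{cs} \le F^\circ_s \le F_{s/c}$ for small $s \ge 0$.
Composing kernels we obtain for all $t \ge 0$ a factorization of the continuation morphism
\begin{equation} \label{e:sand}
K_{ct} \ra K_t^\circ \ra K_{t/c} .
\end{equation}

Cohomology of $X_t$, equivariant or not, is always taken with compact supports
and with the degree lowered by $nk$. By the join property we may replace $X_t$ by the set on which
every summand is non-positive. Hence $H^*(X_t) = H^*(\Delta;K_t)$.
For even $k$ this set is the fibre product over $(q_0,q_{k/2})$ of two copies of one
space, which are exchanged by $\sigma$. Therefore
\begin{equation} \label{e:H}
H^*_\sigma (X_t) = \ch (K_{t/2}), \qquad \text{where } \;
\ch (K) := H^*_\sigma (Q \times Q; K \otimes K)
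\end{equation}
and $\sigma$ exchanges the two factors $K$. The functor $\ch$ sends quasi-isomorphisms to
isomorphisms and so is defined on the derived category.
In particular, these groups and their restriction maps do not depend on $k$.

Let $\Lambda$ be the space of continuous loops $\RR/\ZZ \ra Q$, on which $\sigma$ acts by
reflection and $\rho$ by half a turn. Let $P_m \subset \Lambda$ consist of the geodesic $k$-gons
with sides at most $2\pi m/k$. By the computation above and the Thom isomorphism for
$\bigoplus_j T_{\bar q_j}Q \ra P_m$, the spaces $X^\circ_{2\pi m}$ and $P_m$ have the same cohomology.
For $2\pi m \ge ct$ and $k$ large we have $X_t \subset X^\circ_{2\pi m}$.
Restriction thus gives maps
\[
r_t \colon H^*_\sigma (\Lambda) \ra H^*_\sigma (X_t), \qquad
r_t \colon B_\infty := H^*_\sigma (\Lambda,Q) \ra B_t := H^*_\sigma (X_t,X_0),
\]
and likewise for $V$. Since $H^*_\sigma(\Lambda) \ra H^*_\sigma(Q) = H^*_\sigma(X_0)$ is onto,
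$B_\infty$ and $B_t$ are the kernels of the restrictions to $H^*_\sigma(Q)$.

Let $\Pi$ be the direct image of the constant sheaf under the endpoint map from the
space of paths to $Q \times Q$. Its cohomology sheaves are constant, of rank one in
degrees $0,d,2d,\dots$ and zero otherwise, and $\ch(\Pi) = H_\sigma^*(\Lambda)$.
Since $n \ge 3$, we have $H^{jd}(Q)=0$ for $j>0$. By \eqref{e:hom},
$\Hom(\Pi,K_t) = \Hom (\Pi,\FF_\Delta) = \FF$.
We write $u$ for the non-zero morphism from $\Pi$ to any $K_t$ or $K_t^\circ$.
Under \eqref{e:H}, $r_t = \ch(u)$.

\step{3}{Let $a$ be a period and let $e \in H^n_\sigma$ be the pull-back of the generator
of $H^n(Q)$ under evaluation at the vertex $q_0$. For small $\eps$ the number
$\beta(a) = \dim H^*(X_{a+\eps},X_{a-\eps})$ is finite, and
$H^*_\sigma (X_{a+\eps},X_{a-\eps})$ has dimension $\beta(a)/2$ and is annihilated by $e$.
If $\cp(S)$ is finite, then $\beta$ is bounded.}
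Up to a shift these are the groups of the pair of compact manifolds
$(\Sigma_{a+\eps},\Sigma_{a-\eps})$. By the deformation lemma and excision they are the groups of
$(\Sigma_a \cap U, \Sigma_a \cap U \setminus \Crit_a)$ for any invariant neighbourhood $U$ of $\Crit_a$.
They split into the local groups of the critical circles, which $\sigma$ permutes freely.
The set $q_0(\Crit_a)$ is a finite union of smooth curves and misses a point of $Q$.
Hence $e$ vanishes on $U$ if $U$ is small.

The last claim follows by the argument of \cite{GM}. Fix $x \in \cp(S)$, and let $N$ be a
common multiple of the orders of the roots of unity among its Floquet multipliers.
Consider the circle $x$ at level $mA(x)$, take $k$ divisible by $m$, and set $m' = \gcd(m,N)$.
The shift by $k' = km'/m$ fixes this circle pointwise, and on the fixed manifold of the
shift $\theta_k$ is a multiple of $\theta_{k'}$. Both functions have the same nullity along the circle.
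By the Morse lemma with parameters, $\theta_k$ is near the circle the sum of its
restriction and a non-degenerate quadratic form on the normal bundle.
Up to a shift, the local group is thus that of $x$ at level $m'A(x)$.
Its dimension is at most $\beta(m'A(x))$, and $m' \le N$.
Given $a$, we can choose $k$ divisible by all multiplicities occurring at level $a$, and the claim follows.

\smallskip
If $]s,t]$ contains no period, then $\{s<\theta_k \le t\}$ is a product with a half-open
interval, and $H^*_\sigma(X_t,X_s)=0$. Hence $B_t$ is finite dimensional and changes only at periods.

\step{4}{Set $E_m = K^\circ_{m\pi}$. There are a non-decreasing function
$m \colon [0,\infty[\; \ra \ZZ_{\ge 0}$ and a constant $C_1$ such that
\begin{equation} \label{e:grow}
m \bigl( t+(5+j)c\pi \bigr) \ge m(t)+j-1 \quad \text{for all integers } j \ge 0,
\end{equation}
and such that the following holds for the cohomology sheaves $H^i$.
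\begin{itemize}
\item[(i)] For $i > m(t)d$, the map $H^i(K_{t+C_1}) \ra H^i(K_t)$ vanishes.
\item[(ii)] For $i < m(t)d$, its image lies in $u(H^i(\Pi))$, and
$H^i(\Pi) \ra H^i(K_{t+C_1})$ is injective.
\end{itemize}}
Each of the sheaves $\Pi^y$, $K_t^y$, $E_m^y$ has global cohomology $\FF$ in degree $0$.
Call a morphism between two of them {\it essential}\, if it is an isomorphism on global
cohomology, and write $F \succeq F'$ if there is an essential morphism $F \ra F'$.
By \eqref{e:hom}, the continuation morphisms, those in \eqref{e:sand} and $u$ are essential,
and $K_t \circ$ and $E_m \circ$ preserve essential morphisms.
Moreover, there is just one non-zero morphism from $\Pi^y$ to any $K_t^z$ or $E_m^z$, and it is essential.

We first compute $E_m$. By Step~2 and (K1), $K^\circ_s$ is the constant sheaf on
$\{\dist \le s\}$ for $0 \le s \le \pi/2$. The stalks of $E_1 = K^\circ_{\pi/2} \circ K^\circ_{\pi/2}$
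are thus the cohomology groups of intersections of two closed hemispheres. This gives a triangle
$\FF_{Q \times Q} \ra E_1 \ra \FF_{\{q'=-q\}}[-d]$.
Compose it with $E_m$ and use (K3). By induction, the cohomology of $E_m$ is $\FF_{Q \times Q}$ in degrees
$0,d,\dots,(m-1)d$, is $\FF_{\{q'=(-1)^mq\}}$ in degree $md$, and vanishes otherwise.
Let $Z$ be the cone of $u \colon \Pi \ra E_m$. Its cohomology sheaves in degrees $\le md-2$ are constant.
The lowest non-zero one among them would give $Z^y$ a non-zero global cohomology class, and so they all vanish. Hence
\begin{equation} \label{e:E}
Z \text{ lies in degrees } \ge md-1 \quad \text{and} \quad \tau_{<md}\, \Pi \cong \tau_{<md}\, E_m ,
\end{equation}
where $\tau$ denotes truncation.
In particular, $E_m^y \succeq E_{m'}^z$ implies $m \ge m'-1$.
Further, $E_1^y \succeq \delta_z$ for all $y,z$. Together with \eqref{e:sand} this gives
\begin{equation} \label{e:rules}
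E^y_{m+1} \succeq E^z_m, \qquad K^y_{t+c\pi} \succeq K_t^z, \qquad
K_t^y \succeq E_m^z \;\Rightarrow\; K^y_{t+c\pi} \succeq E^z_{m+1} .
\end{equation}

The main point is the following alternative: for all $t$, $m$ and $y$,
\begin{equation} \label{e:alt}
E^y_{m+1} \succeq K_t^y \qquad \text{or} \qquad K_t^y \succeq E_m^{-y} .
\end{equation}
To see this, let $z=(-1)^{m+1}y$ and let $\alpha$ generate the stalk $H^{md}(\Pi^y)_z$.

Assume that $u(\alpha)=0$ in $H^{md}(K_t^y)_z$. Let $L = \tau_{\le md}\, \Pi^y$. As $(m+1)d+1=md+n$, we have a triangle
\[
\delta_z[-md-n] \ra L \ra E^y_{m+1} .
\]
Its first arrow is a class in the local cohomology $H^{md+n}_{\{z\}}(L)$.
This group is spanned by the cup product of $\alpha$ with the Thom class of the point $z$,
and so it is mapped to zero in $H^{md+n}_{\{z\}}(K_t^y)$.
Hence $L \ra K_t^y$ extends to $E^y_{m+1}$. The extension is essential, as it does not kill $1 \in H^0(Q;L)$.

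Assume that $u(\alpha) \ne 0$. A linear form on $H^{md}(K_t^y)_z$ which does not vanish on $u(\alpha)$
is a morphism $g \colon K_t^y \ra \delta_z[-md]$ with $gu \ne 0$.
Let $L' = \tau_{<md}\, E_m^{-y}$. By (K1) and (K3), the obstruction to lifting $g$ to $E_m^{-y}$ lies in
\[
\Hom (K_t^y,L'[1]) \cong \Hom (\delta_y,L'[1]) = H^{1-n}(L')_y = 0 .
\]
The lift is non-zero on $\Pi^y$ and hence essential. This proves \eqref{e:alt}.

Let $m(t)$ be the least $m$ such that $E_m^z \succeq K_t^y$ for all $y,z$. It exists by \eqref{e:sand} and \eqref{e:rules}.
If $m(t) \ge 3$, then by \eqref{e:rules} the relation $E^y_{m(t)-2} \succeq K_t^y$ fails for some $y$,
and \eqref{e:alt} gives $K_t^y \succeq E^{-y}_{m(t)-3}$. If $m(t)<3$ we use $K_t^y \succeq E_0^y$ instead.
In both cases \eqref{e:rules} yields
\[
K^y_{t+(5+j)c\pi} \succeq E^z_{m(t)+j} \qquad \text{for all } y,z \text{ and } j \ge 0 .
\]
This implies \eqref{e:grow}. With $C_0 = 5c\pi$ it also provides essential morphisms
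\begin{equation} \label{e:col}
K^y_{t+C_0} \ra E^y_{m(t)} \ra K_t^y .
\end{equation}

Applying $K_{-t} \circ$ to their composite and to the continuation morphism, we get two essential
morphisms $K^y_{C_0} \ra \delta_y$. By \eqref{e:sand} there are $l$ and $C_1$, independent of $t$ and $y$,
such that $K_{C_1} \ra K_{C_0}$ factors through $E_l$. Since $\Hom (E_l^y,\delta_y) = \FF$,
our two morphisms agree on $K^y_{C_1}$. Therefore the continuation $K^y_{t+C_1} \ra K_t^y$ factors through
\eqref{e:col}. Essential morphisms commute with $u$, and so (i) and (ii) follow on each stalk from the description of $E_m$.

\step{5}{There is a constant $C_2$ such that for every $t \ge 0$ and a suitable $m$ the
continuation morphism $K_{t+C_2} \ra K_t$ factors as
\[
K_{t+C_2} \ra E_{m+3} \ra E_m \ra K_t ,
\]
where the middle arrow is continuation and all arrows commute with $u$.}
Sheaves of vector spaces on $Q \times Q$ have injective resolutions of length less than a fixed
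number $N$, see \cite[Exercise III.2]{KS}. This has two standard consequences.
There is no non-zero morphism from a complex in degrees $\ge j+N$ to one in degrees $\le j$.
And a composite of $N$ morphisms of bounded complexes vanishes if each of them vanishes on cohomology sheaves.
Indeed, a Cartan--Eilenberg resolution builds the target from $N$ sums of shifted injective sheaves,
and morphisms to such sums are detected on cohomology.

Let $m_0 = m(t+NC_1)$ and $W = \tau_{\le m_0d}\, K_t$. By (i) and the second fact,
$K_{t+NC_1} \ra \tau_{>m_0d}\, K_t$ vanishes. Continuation thus lifts to $f \colon K_{t+NC_1} \ra W$.
Set $m=m_0+N$. By \eqref{e:E} and the first fact, $fu \colon \Pi \ra W$ extends to $g \colon E_m \ra W$.

Set $M = (m+3)d+N$. By \eqref{e:grow} we find $s \ge t+NC_1$, with $s-t$ independent of $t$,
such that $m(s-C_1)d \ge M+2$. For $s' \ge s$ let $Z_{s'}$ be the cone of $u \colon \Pi \ra K_{s'}$,
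and complete the continuation morphisms to morphisms of triangles $Z_{s'+C_1} \ra Z_{s'}$.
By (ii), in degrees $\le M$ the cohomology of $Z_{s'}$ is the cokernel of $u$, and these morphisms vanish on it.
So the composite $Z_{s'+NC_1} \ra Z_{s'}$ factors through $\tau_{>M} Z_{s'+NC_1}$.
It therefore annihilates every morphism from $Z_{s'}$ to a complex in degrees $\le (m+3)d$.

We use this twice. First, it annihilates $Z_s \ra \Pi[1] \ra E_{m+3}[1]$.
Hence $u \colon \Pi \ra E_{m+3}$ extends to $K_{s+NC_1} \ra E_{m+3}$.
We now have two morphisms $K_{s+NC_1} \ra W$, one through $f$ and one through $E_{m+3}$, $E_m$ and $g$.
They agree on $\Pi$, and so their difference factors through $Z_{s+NC_1}$.
Hence they agree on $K_{s+2NC_1}$. Composing with $W \ra K_t$ proves the claim.

\step{6}{Let $v \in H^1(BV)$ be the character with kernel $\{1,\sigma\}$.
Let $J \subset B_\infty$ be the image of $H_V^*(\Lambda,Q)$, and let $J_0 \subset J$
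be the image of its $v$-torsion. Then $B_\infty = J + eJ_0$.}
Let $\Lambda_l$ be the space of $W^{1,2}$-loops with $\|\dot\gamma\|_{L^2} \le 2\pi l+1$.
The round energy is a Morse--Bott function. Its critical manifold $O_l$ of $l$-fold great circles
is the unit tangent bundle of $Q$ and has index $\mu_l = (2l-1)d$, see \cite{Kl}.
For both groups, the cohomology of $(\Lambda_l,\Lambda_{l-1})$ is that of $O_l$ times a Thom class
of degree $\mu_l$. The cohomology of $(\Lambda,\Lambda_l)$ vanishes below degree $\mu_{l+1}$,
and in this degree restriction from $V$ to $\sigma$ is injective. Since $n \ge 3$,
\begin{equation} \label{e:gap}
\mu_l+n+1 \le \mu_{l+1} .
\end{equation}
Thus the Thom class extends to a class $\tilde b_l \in H_V^{\mu_l}(\Lambda,\Lambda_{l-1})$.
We write $b_l$ for its restriction to $\sigma$, and also for its image in $B_\infty$.

Let $w$ be the character with kernel $\{1,\rho\}$.
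The quotient $O_l/\sigma$ is the projectivized tangent bundle, whose cohomology has the basis
$w^i$, $ew^i$ with $0 \le i<n$. Hence $H^*_\sigma(\Lambda,\Lambda_{l-1}) \ra H^*_\sigma(\Lambda_l,\Lambda_{l-1})$
is onto, and all connecting maps in $\sigma$-equivariant cohomology vanish. It follows that
the classes $w^ib_l$, $ew^ib_l$ form a basis of $B_\infty$, that
$H^*_\sigma(\Lambda) \ra H^*_\sigma(\Lambda_m)$ is onto, and that $b_l$ vanishes on $\Lambda_m$ exactly if $l>m$.
As $J$ and $J_0$ are invariant under $w$ and $b_l \in J$, it remains to show that
$eb_l \in J$ for even $l$ and $b_l \in J_0$ for odd $l$.

For even $l$, $\rho$ acts trivially on $O_l$. So $e$ times the Thom class lifts to
$H_V^*(\Lambda_l,\Lambda_{l-1})$. The coboundary of the lift in $H_V^{\mu_l+n+1}(\Lambda,\Lambda_l)$
restricts to zero for $\sigma$, and hence vanishes by \eqref{e:gap}.
The lift thus extends to $(\Lambda,\Lambda_{l-1})$, and by \eqref{e:gap} the extension restricts to $eb_l$.

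For odd $l$, we have $\gamma(\frac12)=-\gamma(0)$ on $O_l$. So evaluation at $0$ induces a map
$O_l/V \ra \RR P^n$ which classifies $v$, and $v^{n+1}=0$ on $O_l$. Hence $v^{n+1}\tilde b_l$ comes from a class in
$H_V^{\mu_l+n+1}(\Lambda,\Lambda_l)$. This class restricts to zero for $\sigma$, because $v$ does and
$H^*_\sigma(\Lambda,\Lambda_l) \ra H^*_\sigma(\Lambda,\Lambda_{l-1})$ is injective.
By \eqref{e:gap} it vanishes, and $b_l \in J_0$.

\step{7}{There is a constant $C$ such that for every $t \ge 0$,
\begin{itemize}
\item[(a)] the image of $B_{t+C} \ra B_t$ is $I_t := r_t(B_\infty)$;
\item[(b)] there is $b \in J_0$ with $r_t(b)=0$ and $r_{t+C}(b) \neq 0$.
\end{itemize}}
Let $C=2C_2$ and take $k$ large and even. Applying $\ch$ to Step~5 at time $t/2$, we factor the restriction map as
\[
H^*_\sigma(X_{t+C}) \ra H^*_\sigma(P_{m+3}) \ra H^*_\sigma(P_m) \ra H^*_\sigma(X_t) ,
\]
compatibly with the maps from $H^*_\sigma(\Lambda)$.

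Clearly $P_l \subset \Lambda_l$. For $\gamma \in \Lambda_l$ let $\nu$ be the probability measure on $\RR/\ZZ$ proportional to
$(1+|\dot\gamma|)\,ds$. Cut the circle, starting at $0$, into $k$ arcs of equal measure.
The images of the cut points form a polygon in $P_{l+1}$, since $|\dot\gamma|\,ds \le (2\pi l+2)\nu$.
This defines a $\sigma$-equivariant map $\Lambda_l \ra P_{l+1}$.
On $P_l$ it is equivariantly homotopic to the inclusion, through the convex combinations of $\nu$ and $ds$.
As a map to $\Lambda$ it is equivariantly homotopic to the inclusion as well:
move the polygon along short geodesics to the reparametrized loop, and then undo the reparametrization.

Thus $H^*_\sigma(P_{m+3}) \ra H^*_\sigma(P_m)$ factors through $H^*_\sigma(\Lambda_m)$,
onto which $H^*_\sigma(\Lambda)$ surjects. This proves (a).
For (b) take $b=b_l$, where $l \in \{m+1,m+2\}$ is odd. It vanishes on $P_m \subset \Lambda_m$.
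It does not vanish on $\Lambda_{m+2}$, and hence not on $P_{m+3}$.

\step{8}{Set $D(t) = \dim B_t/I_t$. If $2t$ is not a period, then $D(2t) \ge D(t)$.
The inequality is strict if $e$ annihilates a non-zero element of $r_{2t}(J_0)$.}
Let $k$ be large and even, let $Y = X^{2k}_{2t} \setminus X^{2k}_0$, and consider the graded
$\FF[v]$-module $R = H_V^*(Y)$. The Gysin sequence
\[
\cdots \ra R \xrightarrow{\;v\;} R \ra B_{2t} \ra R \xrightarrow{\;v\;} \cdots
\]
shows that $R/vR \subset B_{2t}$. So $R$ is a finite sum of cyclic modules.
If $\kappa$ of them are torsion, then $\dim B_{2t} = \operatorname{rank} R + 2\kappa$.

By the localization theorem, restriction from $Y$ to $Y^\rho \cup Y^{\sigma\rho}$ becomes an
isomorphism after inverting $v$. The fixed manifolds of $\sigma\rho$ and of $V$ contain no
critical point of $\theta_{2k}$ by Step~1. By symmetry, the restrictions of $\theta_{2k}$ to them have no
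critical points either. So $Y^{\sigma\rho}$ and $Y^V$ are products with half-open intervals and
have no compactly supported cohomology. Therefore the restriction
\[
R \ra H_V^*(Y^\rho) = B_t[v]
\]
becomes an isomorphism after inverting $v$. Hence
\begin{equation} \label{e:dim}
\dim B_{2t} = \dim B_t + 2\kappa .
\end{equation}

Let $R' \subset R$ be the image of $H_V^*(\Lambda,Q)$. The Thom class used to define $r_{2t}$ restricts on the fixed
set to the Thom class used for $r_t$, times the Euler class of the part of
$\bigoplus_j T_{\bar q_j}Q$ on which $\rho$ acts by $-1$. This bundle extends equivariantly over
$\Lambda^\rho \cong \Lambda$, by evaluating loops at the midpoints of the $2k$ time intervals.
So $R'$ is mapped into $I_t[v]$, and $\operatorname{rank} R' \le \dim I_t$.

Now $r_{2t}(J)$ is the image of $R'$ in $R/vR$. The torsion of $R$ maps onto a
$\kappa$-dimensional subspace of $R/vR$ which contains $r_{2t}(J_0)$. Modulo this subspace,
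the image of $R'$ has dimension at most $\operatorname{rank} R'$. Thus
$\dim r_{2t}(J) \le \dim I_t+\kappa$ and $\dim r_{2t}(J_0) \le \kappa$. By Step~6,
\[
\dim I_{2t} \le \dim r_{2t}(J) + \dim e\, r_{2t}(J_0) \le \dim I_t + 2\kappa ,
\]
and the last inequality is strict if $e$ is not injective on $r_{2t}(J_0)$.
Comparing with \eqref{e:dim} we obtain the claim.

\step{9}{The set $\cp(S)$ is infinite.}
By Step~7\,(b), every closed interval of length $C$ in $[0,\infty[$ contains a period $a$ for which some $b \in J_0$
satisfies $r_{a-\eps}(b)=0$ and $r_{a+\eps}(b) \ne 0$. We call such a period a {\it birth}.
The class $r_{a+\eps}(b)$ comes from $H^*_\sigma(X_{a+\eps},X_{a-\eps})$, and so
$e$ annihilates it by Step~3. Step~8 now shows that
\begin{equation} \label{e:strict}
D(t) \ge D(t/2)+1 \quad \text{for all $t$ between a birth and the next period.}
\end{equation}
On the other hand, Step~7\,(a) and Step~3 give, for $t$ not a period,
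\begin{equation} \label{e:bound}
D(t) \le \sum_{t<a<t+C+1} \beta(a) .
\end{equation}
Suppose that $\cp(S)$ is finite. Then $D$ is bounded by Step~3 and \eqref{e:bound}.
Its maximum over the non-periods is attained on an open interval $I$.
By Step~8 it is attained at every non-period in $2^jI$, for every $j \ge 0$.
For large $j$ this interval contains a birth, in contradiction to \eqref{e:strict}.
\proofend

The proof also says something about the growth of the periods.
We call $S$ {\it non-degenerate}\, if $1$ is a simple eigenvalue of $d\gf^a$ on $T_zS$
for every period $a$ and every fixed point $z \in S$ of $\gf^a$.

\bigskip \noindent
{\bf Theorem~2.}
{\it For every non-degenerate reversible starshaped hypersurface $S \subset T^*S^n$, $n \ge 3$,
\[
\sum_{x \in \cp(S)} \frac{1}{A(x)} \,=\, \infty .
\]}

\noindent {\it Proof. \;}
Suppose that the sum is finite. Then there are $O(t)$ critical circles below level $t$,
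and each contributes $2$ to $\beta$. By \eqref{e:bound}, the mean
$\bar D(t) = \frac1t \int_t^{2t} D$ is bounded as $t \ra \infty$.

Given $\eta>0$, choose a finite subset of $\cp(S)$ outside of which the sum is less than $\eta$.
The remaining characteristics have at most $2\eta t$ periods below $2t$.
If $\delta \in\; ]0,1[$ is small and $t$ is large, at most $\eta t$ pairs of distinct periods below $2t$ of the
finite subset differ by less than $\delta$. Indeed, rational ratios $A(x)/A(x')$ give no such pair,
and irrational ratios give $O(\delta t)$ pairs by equidistribution.
For large $t$ the interval $[t,2t-1]$ contains at least $t/2C$ births.
All but $5\eta t$ of them are followed by a gap of length at least $\delta$ without periods.
Taking $\eta = 1/20C$, we conclude from Step~8 and \eqref{e:strict} that
\[
\bar D(t) \ge \bar D(t/2) + \delta/4C
\]
for all large $t$. So $\bar D$ is unbounded, a contradiction.
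\proofend

\noindent
By lifting, both theorems extend to manifolds finitely covered by $S^n$.
Steps 4 and 5 do not use reversibility and apply to every starshaped hypersurface in $T^*S^n$.
They do use that $S$ is starshaped. We do not know whether infinitely many closed
characteristics exist on almost every hypersurface of an arbitrary reversible
thickening which encloses the zero section.

\end{document}
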